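\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbH}{{\mathbb{H}}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\gh}{{\mathfrak h}}
\newcommand{\gv}{{\mathfrak v}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Subadditivity of Dirichlet Frequencies]{Subadditivity of Dirichlet Frequencies,
Robin Realizations, and the Optimal Dimension-Free Bound on Eigenvalue Ratios}
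\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the square roots of the Dirichlet eigenvalues of an arbitrary bounded open set in
$\bbR^n$ form a subadditive sequence. This remains true in the presence of a magnetic field and
a nonnegative potential and, after subtraction of the bottom of the spectrum, in hyperbolic
space. A mixed version for Robin and Dirichlet eigenvalues contains Friedlander's inequality.

It follows that the one-dimensional bound
$\lambda_m/\lambda_\ell\leq\lceil m/\ell\rceil^2$ of Ashbaugh and Benguria holds in all
dimensions, and hence is the optimal dimension-free bound. For planar membranes we obtain
$\lambda_{2k}<4\lambda_k$ for all $k$, which cannot be deduced from Yang's inequalities.
The optimal constants in $\bbR^n$ for a fixed $n\geq 2$ are not determined.
\end{abstract}

\maketitle

{\scriptsize{\tableofcontents}}

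\section{Introduction}

This paper establishes a universal inequality which bounds the eigenvalue with index $j+k$ of a
Dirichlet Laplacian in terms of the eigenvalues with indices $j$ and $k$ alone. We begin by
describing the inequality and its consequences in the simplest setting, and then explain how the
article is arranged.

Let $\Omega\subset\bbR^n$, $n\geq1$, be a nonempty bounded open set, and let
$0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of the Dirichlet Laplacian in
$L^2(\Omega)$. Our main result is
\begin{equation}\label{main}
 \sqrt{\lambda_{j+k}}\leq\sqrt{\lambda_j}+\sqrt{\lambda_k},\quad j,k\in\bbN.
\end{equation}
No assumption on the boundary or the topology of $\Omega$ is needed. For an interval one has
equality for all $j$ and $k$, while for $n\geq2$ the inequality is strict. Iterating
\eqref{main} gives
\begin{equation}\label{ratio}
 \lambda_m\leq\lceil m/\ell\rceil^2\,\lambda_\ell,\quad \ell,m\in\bbN,
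\end{equation}
and the choice $j=1$ gives the gap estimate
\begin{equation}\label{gap}
 \lambda_{k+1}-\lambda_k\leq 2\sqrt{\lambda_1\lambda_{k+1}}-\lambda_1,\quad k\in\bbN.
\end{equation}

The problem of bounding eigenvalue ratios independently of the domain goes back to Payne,
P\'olya, and Weinberger \cite{PPW56}, who proved $\lambda_{k+1}\leq3\lambda_k$ in the plane.
For Schr\"odinger operators with nonnegative potentials on an interval it was solved by Ashbaugh
and Benguria \cite{AB89}, who obtained \eqref{ratio} in that case. Their methods are specific to
ordinary differential equations. In higher dimensions they showed that $\lambda_2/\lambda_1$ is
maximal for the ball \cite{AB92}, and that the same constant, about $2.539$ in the plane, bounds
$\lambda_4/\lambda_2$ \cite{AB93}. The corresponding question for the doubling ratio
$\lambda_{2k}/\lambda_k$ with general $k$ is raised in \cite{As99}. For arbitrary indices the
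standard tool is Yang's inequality (see, e.g., \cite{As02}, \cite{CY07}, \cite{HH08},
\cite{HS97}, and, for a recent use of the underlying sum rules in the plane, \cite{Sp26}). For
$n=2$ it yields $\lambda_{2k}\leq5.13\,\lambda_k$, and it cannot yield any constant below $5$
that is valid for all $k$ (cf.\ Appendix~\ref{sA}). In contrast, \eqref{main} gives
\begin{equation}\label{double}
 \lambda_{2k}<4\lambda_k,\quad k\in\bbN,\ n\geq 2.
\end{equation}
The closest predecessor of \eqref{gap} is the estimate
$\lambda_{k+1}-\lambda_k\leq4(\lambda_1\lambda_{k+1}/n)^{1/2}$ of Chen, Zheng, and Yang
\cite{CZY16}, which \eqref{gap} improves for $n\leq4$. To the best of our knowledge,
\eqref{main} is new for every $n\geq2$.

We should be clear about the sense in which these results are optimal. For each pair $\ell,m$
the constant in \eqref{ratio} is the smallest one that is valid in all dimensions, and the
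extremal sets are one-dimensional. We do not find the best constant for subsets of $\bbR^n$
with a fixed $n\geq2$. Moreover, Yang's inequality gives a doubling constant below $4$ when
$n\geq3$, and it gives the Weyl order $(m/\ell)^{2/n}$ for large $m/\ell$. The decisive new case
of \eqref{ratio} is therefore \eqref{double} in the plane.

All our results rest on one identity for quadratic forms, which is derived in
Section~\ref{s2}. Given trial spaces with frequencies below $a$ and $b$, we multiply the first by
$e^{-ibx_1}$ and the second by $e^{iax_1}$. In momentum space this places two balls of radii $a$
and $b$ side by side inside the ball of radius $a+b$. The two spaces are not orthogonal, and
their Fourier transforms are not confined to these balls. Nevertheless, the error terms combine
into a sum of squares with the favorable sign (Lemma~\ref{lid}), so that the negative indices of
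the forms add. Related trial functions have been used before. Friedlander \cite{Fr91} and Filonov
\cite{Fi05} employ a plane wave, which in \cite{Fi05} is added to a space of Dirichlet
eigenfunctions, and \cite{CZY16} uses a plane wave times a single eigenfunction. What is
different here is that both spaces are modulated, each with the frequency of the other.

In Section~\ref{s3} we prove \eqref{main} for magnetic Schr\"odinger operators with nonnegative
potentials. We also treat Robin realizations with a nonnegative boundary coefficient, whose
eigenvalues $\mu_1\leq\mu_2\leq\cdots$ are shown in Theorem~\ref{trobin} to satisfy
\begin{equation}\label{mixed}
 \sqrt{\mu_{j+k}}\leq\sqrt{\mu_j}+\sqrt{\lambda_k},\quad j,k\in\bbN.
\end{equation}
For the Neumann Laplacian and $j=1$ this is Friedlander's inequality $\mu_{k+1}\leq\lambda_k$.

Section~\ref{s4} deals with Riemannian manifolds. For bounded open subsets of hyperbolic space
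$\bbH^n$ we obtain
\begin{equation}\label{hyp}
 \sqrt{\lambda_{j+k}-\kappa}\leq\sqrt{\lambda_j-\kappa}+\sqrt{\lambda_k-\kappa},
 \quad \kappa=(n-1)^2/4.
\end{equation}
In particular, $\lambda_{2k}-\kappa\leq4(\lambda_k-\kappa)$. This strengthens, in both the index
and the constant, the bound $\lambda_{k+1}-\kappa\leq5(\lambda_k-\kappa)$ which follows from the
inequality of Cheng and Yang \cite{CY09}. The general theorem of that section has equality cases
in every dimension. Appendix~\ref{sA} contains the comparison with Yang's inequality quoted above.

We close with our notation. The scalar product $(\,\cdot\,,\,\cdot\,)$ of a complex Hilbert
space $\cH$ is linear in the first argument, and $\|\cdot\|$ is the norm. For a Hermitian form
$\gh$ we abbreviate $\gh[u]=\gh[u,u]$. Eigenvalues are listed in nondecreasing order, repeated
according to multiplicity, and indexed by $\bbN=\{1,2,\dots\}$. The smallest integer not less
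than $x$ is $\lceil x\rceil$.

\section{On the Negative Index of Modulated Quadratic Forms}\label{s2}

Let $\gh$ be a nonnegative Hermitian form on an infinite-dimensional linear subspace $\cD$ of a
complex Hilbert space $\cH$. For $a>0$ we put
\begin{equation}
 \gh_a[u]=\gh[u]-a^2\|u\|^2,\quad u\in\cD.
\end{equation}

\begin{definition}\label{dindex}
The {\it negative index} $N(a;\cD)$ is the supremum of the dimensions of all finite-dimensional
subspaces $\cL\subset\cD$ such that $\gh_a[u]<0$ for $u\in\cL\backslash\{0\}$. The
{\it min-max values} of $\gh$ on $\cD$ are
\begin{equation}
 \nu_j(\cD)=\inf_{\substack{\cL\subset\cD\\ \dim(\cL)=j}}\
 \max_{u\in\cL,\,\|u\|=1}\gh[u],\quad j\in\bbN.
\end{equation}
\end{definition}

Since the unit sphere of $\cL$ is compact,
\begin{equation}\label{equiv}
 N(a;\cD)\geq j\ \text{ if and only if }\ \nu_j(\cD)<a^2.
\end{equation}
If $\cD$ is a form core of a self-adjoint operator with compact resolvent and $\gh$ is its form,
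then $\nu_j(\cD)$ is the $j$th eigenvalue of this operator (cf.\ \cite[Section~4.5]{Da95}).

The forms of interest to us split into the square of a momentum and a remainder which is
unaffected by translations of that momentum.

\begin{hypothesis}\label{habs}
Let $\cD_0\subseteq\cD$ be infinite-dimensional linear subspaces of $\cH$, let $P:\cD\to\cH$ be
linear, let $\gv$ be a nonnegative Hermitian form on $\cD$, and let
\begin{equation}
 \gh[u]=\|Pu\|^2+\gv[u],\quad u\in\cD.
\end{equation}
Suppose that there are unitary operators $W(t)$, $t\in\bbR$, in $\cH$ such that the following
conditions hold:\\[1mm]
$(i)$ $W(t)\cD\subseteq\cD$ and $W(t)\cD_0\subseteq\cD_0$ for $t\in\bbR$.\\[1mm]
$(ii)$ $PW(t)u=W(t)(P+t)u$ and $\gv[W(t)u]=\gv[u]$ for $t\in\bbR$ and $u\in\cD$.\\[1mm]
$(iii)$ $(Pu,v)=(u,Pv)$ for $u\in\cD$ and $v\in\cD_0$.
\end{hypothesis}

We do not require $P$ to be symmetric on $\cD$, which is what permits Robin boundary conditions
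later on. Clearly, Hypothesis~\ref{habs} remains valid if $\cD$ is replaced by $\cD_0$.

\begin{lemma}\label{lid}
Assume Hypothesis~\ref{habs}. Let $a,b>0$, $c=a+b$, $u\in\cD$, $v\in\cD_0$, and put
\begin{equation}\label{fg}
 f=W(-b)u,\quad g=W(a)v.
\end{equation}
Then
\begin{equation}\label{id}
 \gh_c[f+g]=\frac{c}{a}\,\gh_a[u]+\frac{c}{b}\,\gh_b[v]
 -\frac{1}{ab}\Big(\|b(P+c)f-a(P-c)g\|^2+\gv[bf-ag]\Big).
\end{equation}
\end{lemma}

\begin{proof}
We treat the diagonal terms, the mixed term, and the form $\gv$ in turn.\\[1mm]
{\it Step 1.} By Hypothesis~\ref{habs}\,$(ii)$ one has $(P+b)f=W(-b)Pu$. Since $W(-b)$ is
unitary,
\begin{equation}
 \|Pu\|^2-a^2\|u\|^2=\|Pf\|^2+2b\Re(Pf,f)+(b^2-a^2)\|f\|^2.
\end{equation}
Using $\frac ca-1=\frac ba$ and $\frac ca(b^2-a^2)+c^2=\frac ba c^2$, one obtains
\begin{equation}\label{diag1}
 \frac ca\big(\|Pu\|^2-a^2\|u\|^2\big)-\big(\|Pf\|^2-c^2\|f\|^2\big)=\frac ba\|(P+c)f\|^2.
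\end{equation}
In the same way, $(P-a)g=W(a)Pv$ leads to
\begin{equation}\label{diag2}
 \frac cb\big(\|Pv\|^2-b^2\|v\|^2\big)-\big(\|Pg\|^2-c^2\|g\|^2\big)=\frac ab\|(P-c)g\|^2.
\end{equation}
{\it Step 2.} As $f\in\cD$ and $g\in\cD_0$, Hypothesis~\ref{habs}\,$(iii)$ gives
$(Pf,g)=(f,Pg)$, and hence
\begin{equation}\label{cross}
 (Pf,Pg)-c^2(f,g)=\big((P+c)f,(P-c)g\big).
\end{equation}
Adding \eqref{diag1} and \eqref{diag2} and subtracting twice the real part of \eqref{cross}, one
arrives at
\begin{equation}\label{ppart}
\begin{split}
 &\frac ca\big(\|Pu\|^2-a^2\|u\|^2\big)+\frac cb\big(\|Pv\|^2-b^2\|v\|^2\big)
 -\big(\|P(f+g)\|^2-c^2\|f+g\|^2\big)\\
 &\quad=\frac1{ab}\|b(P+c)f-a(P-c)g\|^2.
\end{split}
\end{equation}
{\it Step 3.} Since $\gv[u]=\gv[f]$ and $\gv[v]=\gv[g]$,
\begin{equation}\label{vpart}
 \frac ca\gv[u]+\frac cb\gv[v]-\gv[f+g]
 =\frac ba\gv[f]+\frac ab\gv[g]-2\Re\gv[f,g]=\frac1{ab}\gv[bf-ag].
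\end{equation}
The sum of \eqref{ppart} and \eqref{vpart} is \eqref{id}.
\end{proof}

\begin{theorem}\label{tabs}
Assume Hypothesis~\ref{habs}. Then
\begin{equation}\label{super}
 N(a+b;\cD)\geq N(a;\cD)+N(b;\cD_0),\quad a,b>0,
\end{equation}
and
\begin{equation}\label{sub}
 \sqrt{\nu_{j+k}(\cD)}\leq\sqrt{\nu_j(\cD)}+\sqrt{\nu_k(\cD_0)},\quad j,k\in\bbN.
\end{equation}
\end{theorem}

\begin{proof}
Let $\cL\subset\cD$ and $\cL_0\subset\cD_0$ be finite-dimensional subspaces on which $\gh_a$ and
$\gh_b$, respectively, are negative definite, and consider the linear map
\begin{equation}\label{T}
 T:\cL\times\cL_0\to\cD,\quad T(u,v)=W(-b)u+W(a)v.
\end{equation}
By \eqref{id} and the nonnegativity of $\gv$,
\begin{equation}\label{neg}
 \gh_{a+b}[T(u,v)]<0\ \text{ whenever }\ (u,v)\neq(0,0).
\end{equation}
In particular, $T$ is injective. Its range therefore has dimension $\dim(\cL)+\dim(\cL_0)$, and
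$\gh_{a+b}$ is negative definite on it. This proves \eqref{super}.

If $a>\nu_j(\cD)^{1/2}$ and $b>\nu_k(\cD_0)^{1/2}$, then \eqref{equiv} and \eqref{super} imply
$\nu_{j+k}(\cD)<(a+b)^2$. Taking the infimum over $a$ and $b$ yields \eqref{sub}.
\end{proof}

The identity \eqref{id} also gives a necessary condition for equality.

\begin{corollary}\label{ceq}
Assume Hypothesis~\ref{habs}, and let $a,b>0$ and $c=a+b$. Let $\cL\subset\cD$ and
$\cL_0\subset\cD_0$ be subspaces of dimensions $j$ and $k$ on which $\gh_a\leq0$ and
$\gh_b\leq0$, respectively. If $\nu_{j+k}(\cD)\geq c^2$, then there are $u\in\cL$ and
$v\in\cL_0$, not both zero, such that, with $f$ and $g$ as in \eqref{fg},
\begin{equation}\label{eqcase}
 \gh_a[u]=\gh_b[v]=0,\quad \gv[bf-ag]=0,\quad b(P+c)f=a(P-c)g.
\end{equation}
\end{corollary}

\begin{proof}
Each of the four terms on the right-hand side of \eqref{id} is nonpositive on $\cL\times\cL_0$.
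If they vanish simultaneously only for $u=v=0$, then \eqref{neg} holds. As in the preceding proof
this gives $N(c;\cD)\geq j+k$, and so $\nu_{j+k}(\cD)<c^2$ by \eqref{equiv}.
\end{proof}

\section{Schr\"odinger Operators with Dirichlet and Robin Boundary Conditions}\label{s3}

We now apply Theorem~\ref{tabs} to the differential expression $(-i\nabla-A)^2+q$.

\begin{hypothesis}\label{hdir}
Let $\Omega\subset\bbR^n$, $n\geq1$, be a nonempty bounded open set, let
$A=(A_1,\dots,A_n)\in L^\infty(\Omega;\bbR^n)$, and let $0\leq q\in L^\infty(\Omega)$. Denote by
$\lambda_k$, $k\in\bbN$, the eigenvalues of the self-adjoint operator in $L^2(\Omega)$ associated
with the form
\begin{equation}\label{dform}
 \int_\Omega\big(|(-i\nabla-A)u|^2+q|u|^2\big)\,dx,\quad u\in H^1_0(\Omega).
\end{equation}
\end{hypothesis}

\begin{hypothesis}\label{hrob}
In addition to Hypothesis~\ref{hdir}, suppose that $\Omega$ has a Lipschitz boundary with surface
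measure $\sigma$, and let $0\leq\theta\in L^\infty(\partial\Omega)$. Denote by $\mu_j$,
$j\in\bbN$, the eigenvalues of the self-adjoint operator in $L^2(\Omega)$ associated with the form
\begin{equation}\label{rform}
 \int_\Omega\big(|(-i\nabla-A)u|^2+q|u|^2\big)\,dx+\int_{\partial\Omega}\theta|u|^2\,d\sigma,
 \quad u\in H^1(\Omega).
\end{equation}
\end{hypothesis}

Both forms are closed and nonnegative, and their domains embed compactly into $L^2(\Omega)$, so
both operators have compact resolvents.

\begin{lemma}\label{lver}
Assume Hypothesis~\ref{hdir}, and let $\cH=L^2(\Omega)$, $\cD_0=H^1_0(\Omega)$,
$P=-i\partial_1-A_1$, and $W(t)u=e^{itx_1}u$. Then Hypothesis~\ref{habs} is satisfied in each of
the following cases:\\[1mm]
$(i)$ $\cD=H_0^1(\Omega)$ and $\gh$ is the form \eqref{dform}.\\[1mm]
$(ii)$ Hypothesis~\ref{hrob} holds, $\cD=H^1(\Omega)$, and $\gh$ is the form \eqref{rform}.
\\[1mm]
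If, in addition, $n\geq2$, $A=0$, and $\nu_j(\cD)>0$, then in both cases the inequality
\eqref{sub} is strict.
\end{lemma}

\begin{proof}
{\it Step 1.} One has $\gh[u]=\|Pu\|^2+\gv[u]$ with the nonnegative form
\begin{equation}\label{vdef}
 \gv[u]=\sum_{p=2}^n\|(-i\partial_p-A_p)u\|^2+\int_\Omega q|u|^2\,dx
 +\int_{\partial\Omega}\theta|u|^2\,d\sigma,
\end{equation}
where the last term is omitted in case $(i)$. The function $e^{itx_1}$ is smooth, has modulus
one, and does not depend on $x_2,\dots,x_n$. Hence $W(t)$ is unitary and preserves
$H^1(\Omega)$, $H_0^1(\Omega)$, and $\gv$. The product rule gives $PW(t)=W(t)(P+t)$. For
$u\in H^1(\Omega)$ and $v\in C_0^\infty(\Omega)$, the relation $(Pu,v)=(u,Pv)$ follows from the
definition of the weak derivative, and it extends to $v\in H_0^1(\Omega)$ by continuity. Thus
Hypothesis~\ref{habs} holds.\\[1mm]
{\it Step 2.} Now let $n\geq2$ and $A=0$. We shall use the one-dimensional Poincar\'e inequality
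\begin{equation}\label{poincare}
 \|\varphi\|\leq\operatorname{diam}(\Omega)\,\|\partial_2\varphi\|,\quad\varphi\in H_0^1(\Omega).
\end{equation}
Put $a=\nu_j(\cD)^{1/2}$, $b=\nu_k(\cD_0)^{1/2}$, and $c=a+b$. Then $a>0$ by assumption and
$b>0$ by \eqref{poincare}. Suppose that equality holds in \eqref{sub}. Let $\cL$ and $\cL_0$ be
spanned by the first $j$ and the first $k$ eigenfunctions of the operators with form domains
$\cD$ and $\cD_0$, respectively, and choose $u$ and $v$ according to Corollary~\ref{ceq}.

Set $w=bf-ag$. From $\gv[w]=0$ and \eqref{vdef} one gets $\partial_2w=0$. The last equation in
\eqref{eqcase} can be rewritten as
\begin{equation}
 2ac\,g=-(P+c)w.
\end{equation}
Since $P=-i\partial_1$ commutes with $\partial_2$ on distributions in $\Omega$, it follows that
$\partial_2g=0$. As $g\in H_0^1(\Omega)$, \eqref{poincare} implies $g=0$. Therefore $v=0$ and
$u\neq0$.\\[1mm]
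{\it Step 3.} With $g=0$, \eqref{eqcase} reduces to
\begin{equation}
 0=(P+c)f=W(-b)(P+a)u,\ \text{ that is, }\ \partial_1u=-iau.
\end{equation}
Moreover, $u\in\cL$ and $\gh_a[u]=0$, so $u$ is an eigenfunction with eigenvalue $a^2$. Since
$x_1u\in\cD$, one has $\gh[u,x_1u]=a^2(u,x_1u)$, which is a real number. On the other hand, the
product rule shows that $\gh[u,x_1u]-(\partial_1u,u)$ is real. Hence
$(\partial_1u,u)=-ia\|u\|^2$ is real, which is impossible as $a>0$ and $u\neq0$.
\end{proof}

Theorem~\ref{tabs} and Lemma~\ref{lver} now give the two main results of this section.

\begin{theorem}\label{tdir}
Assume Hypothesis~\ref{hdir}. Then
\begin{equation}\label{dirsub}
 \sqrt{\lambda_{j+k}}\leq\sqrt{\lambda_j}+\sqrt{\lambda_k},\quad j,k\in\bbN.
\end{equation}
The inequality is strict if $n\geq2$ and $A=0$.
\end{theorem}

\begin{theorem}\label{trobin}
Assume Hypothesis~\ref{hrob}. Then
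\begin{equation}\label{robsub}
 \sqrt{\mu_{j+k}}\leq\sqrt{\mu_j}+\sqrt{\lambda_k},\quad j,k\in\bbN.
\end{equation}
The inequality is strict if $n\geq2$, $A=0$, and $\mu_j>0$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{tdir} and \ref{trobin}]
In case $(i)$ of Lemma~\ref{lver} one has $\nu_j(\cD)=\nu_j(\cD_0)=\lambda_j$, and
$\lambda_j>0$ for $n\geq2$ and $A=0$ by \eqref{poincare}. In case $(ii)$ one has
$\nu_j(\cD)=\mu_j$ and $\nu_k(\cD_0)=\lambda_k$, because the forms \eqref{rform} and
\eqref{dform} agree on $H_0^1(\Omega)$. The assertions follow from \eqref{sub} and the last
statement of Lemma~\ref{lver}.
\end{proof}

Next we determine the optimal dimension-free bound on eigenvalue ratios.

\begin{corollary}\label{cratio}
Let $\ell,m\in\bbN$. The smallest constant $C$ such that $\lambda_m\leq C\lambda_\ell$ for all
$n$, $\Omega$, $A$, and $q$ as in Hypothesis~\ref{hdir} is
\begin{equation}
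 C=\lceil m/\ell\rceil^2.
\end{equation}
Moreover, \eqref{gap} holds under Hypothesis~\ref{hdir}, and $\lambda_{2k}<4\lambda_k$,
$k\in\bbN$, if $n\geq2$ and $A=0$.
\end{corollary}

\begin{proof}
Induction on $p$ in \eqref{dirsub} gives $\lambda_{p\ell}^{1/2}\leq p\,\lambda_\ell^{1/2}$,
$p\in\bbN$. For $p=\lceil m/\ell\rceil$ one has $m\leq p\ell$, and hence
$\lambda_m\leq p^2\lambda_\ell$. Conversely, let $n=1$, $A=0$, $q=0$, and let $\Omega$ consist of
$\ell$ disjoint open intervals of length $\pi$. Then $\lambda_m=\lceil m/\ell\rceil^2$ for all
$m$, and in particular $\lambda_\ell=1$, so the constant is attained.

Squaring $\lambda_k^{1/2}\geq\lambda_{k+1}^{1/2}-\lambda_1^{1/2}\geq0$ gives \eqref{gap}. The
last assertion is the case $j=k$ of Theorem~\ref{tdir}.
\end{proof}

\begin{remark}
Let $A=0$, $q=0$, and $\theta=0$, so that the $\mu_j$ are the Neumann eigenvalues and $\mu_1=0$.
The two extreme cases $j=1$ and $k=1$ of \eqref{robsub} read
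\begin{equation}
 \mu_{k+1}\leq\lambda_k,\quad \sqrt{\mu_{j+1}}-\sqrt{\mu_j}\leq\sqrt{\lambda_1},\quad j,k\in\bbN.
\end{equation}
The first is the known inequality from \cite{Fr91}, \cite{Fi05}. Indeed, for constant $u$ and
$a\downarrow0$, the trial space \eqref{T} turns into the one in \cite{Fi05}. The second bounds
every gap between consecutive Neumann frequencies by the lowest Dirichlet frequency, and hence,
by domain monotonicity, in terms of $n$ and the inradius of $\Omega$.
\end{remark}

\begin{remark}
Boundedness of $\Omega$, $A$, and $q$ plays no role in Step~1 of the proof of Lemma~\ref{lver} if
one takes $\cD=\cD_0=C_0^\infty(\Omega)$. Therefore \eqref{dirsub} holds for the min-max values
on an arbitrary nonempty open set, with $A\in L^2_{\rm loc}(\Omega;\bbR^n)$ and
$0\leq q\in L^1_{\rm loc}(\Omega)$.
\end{remark}

\section{Laplace--Beltrami Operators and Distance Functions}\label{s4}

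On a Riemannian manifold the coordinate $x_1$ can be replaced by a function whose gradient has
length one. The mean curvature of its level sets then shifts the spectrum.

\begin{hypothesis}\label{hman}
Let $\Omega$ be a nonempty open subset of a smooth Riemannian manifold without boundary, and let
$r\in C^\infty(\Omega)$ be real-valued with $|\nabla r|=1$. Write
$\partial_ru=\langle\nabla u,\nabla r\rangle$ and $h=\Delta r=\operatorname{div}(\nabla r)$, and
suppose that for some $\kappa\in\bbR$,
\begin{equation}\label{Udef}
 U:=\tfrac14h^2+\tfrac12\partial_rh\geq\kappa\ \text{ on }\Omega.
\end{equation}
Denote by $\lambda_k$, $k\in\bbN$, the min-max values of the form $\|\nabla u\|^2$ on
$C_0^\infty(\Omega)\subset L^2(\Omega)$.
\end{hypothesis}

If $\Omega$ is relatively compact, the $\lambda_k$ are its Dirichlet eigenvalues.

\begin{theorem}\label{tman}
Assume Hypothesis~\ref{hman}. Then $\lambda_1\geq\kappa$ and
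\begin{equation}\label{mansub}
 \sqrt{\lambda_{j+k}-\kappa}\leq\sqrt{\lambda_j-\kappa}+\sqrt{\lambda_k-\kappa},
 \quad j,k\in\bbN.
\end{equation}
\end{theorem}

\begin{proof}
Let $\cD=\cD_0=C_0^\infty(\Omega)$, $P=-i(\partial_r+h/2)$, and $W(t)u=e^{itr}u$. By the
divergence theorem the formal adjoint of $\partial_r$ is $-\partial_r-h$, so $P$ is symmetric.
Since $\partial_rr=1$, one has $PW(t)=W(t)(P+t)$. Integrating by parts with respect to the
Riemannian volume, one finds for $u\in\cD$,
\begin{equation}
\begin{split}
 \|Pu\|^2&=\|\partial_ru\|^2+\frac12\int_\Omega h\,\partial_r|u|^2+\frac14\int_\Omega h^2|u|^2\\
 &=\|\partial_ru\|^2-\frac12\int_\Omega(\partial_rh+h^2)|u|^2+\frac14\int_\Omega h^2|u|^2
 =\|\partial_ru\|^2-\int_\Omega U|u|^2.
\end{split}
\end{equation}
With the tangential gradient $\nabla'u=\nabla u-(\partial_ru)\nabla r$ this becomes
\begin{equation}\label{split}
 \|\nabla u\|^2-\kappa\|u\|^2=\|Pu\|^2+\gv[u],\quad
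 \gv[u]=\|\nabla'u\|^2+\int_\Omega(U-\kappa)|u|^2.
\end{equation}
The form $\gv$ is nonnegative by \eqref{Udef}, and it is invariant under $W(t)$ because
$\nabla'r=0$. Hence the form in \eqref{split} satisfies Hypothesis~\ref{habs}. Its min-max values
are $\lambda_k-\kappa\geq0$, and \eqref{mansub} follows from Theorem~\ref{tabs}.
\end{proof}

\begin{corollary}\label{chyp}
Let $\Omega$ be a nonempty bounded open subset of the hyperbolic space $\bbH^n$, $n\geq2$, of
curvature $-1$, and let $\kappa=(n-1)^2/4$. Then the Dirichlet eigenvalues of $\Omega$ satisfy
\eqref{hyp}. In particular, for $k,\ell,m\in\bbN$,
\begin{equation}
 \lambda_m-\kappa\leq\lceil m/\ell\rceil^2(\lambda_\ell-\kappa),\quad
 \lambda_{k+1}-\lambda_k\leq2\sqrt{(\lambda_1-\kappa)(\lambda_{k+1}-\kappa)}.
\end{equation}
\end{corollary}

\begin{proof}
In horospherical coordinates $(r,y)\in\bbR\times\bbR^{n-1}$ the metric of $\bbH^n$ is
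$dr^2+e^{-2r}|dy|^2$. Thus $|\nabla r|=1$, $h=-(n-1)$, and $U=\kappa$, and Theorem~\ref{tman}
applies. The two consequences follow as in the proof of Corollary~\ref{cratio}.
\end{proof}

The final example shows that Theorem~\ref{tman} cannot be improved in any dimension, even for
manifolds of constant curvature $0$ or $-1$.

\begin{example}
Let $n\geq2$, $s\in\{0,1\}$, and $m\in\bbN$. Let $(Y,g_Y)$ be a flat torus of dimension $n-1$,
so small that its first positive Laplace eigenvalue exceeds $m^2$. Consider
$\Omega=(0,\pi)\times Y$ in the manifold $\bbR\times Y$ with the metric $dr^2+e^{-2sr}g_Y$.
Hypothesis~\ref{hman} holds with $U=\kappa=s^2(n-1)^2/4$. Separating variables, the functions
$e^{s(n-1)r/2}\sin(pr)$, $p\in\bbN$, are the Dirichlet eigenfunctions which are constant on $Y$,
and they have the eigenvalues $\kappa+p^2$. By \eqref{split} and $e^{2sr}\geq1$ on $\Omega$, all
other eigenvalues exceed $\kappa+m^2$. Hence $\lambda_p=\kappa+p^2$ for $p\leq m$, and equality
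holds in \eqref{mansub} whenever $j+k\leq m$.
\end{example}

\appendix

\section{Comparison with Yang's Inequalities}\label{sA}

This appendix justifies what was said about the planar doubling ratio in the introduction.
Yang's inequalities (see \cite{As02}, \cite{HS97}) state that the eigenvalues of the Dirichlet
Laplacian on a bounded open set in $\bbR^n$ satisfy
\begin{equation}\label{yang}
 \sum_{p=1}^m(\lambda_{m+1}-\lambda_p)\Big(\lambda_{m+1}-\Big(1+\frac4n\Big)\lambda_p\Big)\leq0,
 \quad m\in\bbN.
\end{equation}

\begin{proposition}
Let $n=2$ and $k\geq2$, and let $S_k$ be the supremum of $\lambda_{2k}/\lambda_k$ over all real
numbers $0<\lambda_1\leq\dots\leq\lambda_{2k}$ which satisfy \eqref{yang} for $m\leq2k-1$. Then
\begin{equation}
 \frac{10k-9}{2k-1}\leq S_k\leq3+\frac3{\sqrt2}.
\end{equation}
In particular, $S_k>4$ for $k\geq3$, and $\liminf_{k\to\infty}S_k\geq5$.
\end{proposition}

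\begin{proof}
For the upper bound, normalize $\lambda_k=1$, put $z=\lambda_{2k}$, and assume without loss of
generality that $z\geq3$. The function $t\mapsto(z-t)(z-3t)$ decreases for $t\leq2z/3$, and its
minimum is $-z^2/3$. Hence \eqref{yang} with $m=2k-1$ implies
\begin{equation}
 k(z-1)(z-3)\leq(k-1)z^2/3\leq kz^2/3.
\end{equation}
Thus $2z^2-12z+9\leq0$, and so $z\leq3+3/\sqrt2$.

For the lower bound, take $\lambda_1=\dots=\lambda_k=1$,
$\lambda_{k+1}=\dots=\lambda_{2k-1}=3$, and $\lambda_{2k}=z=(10k-9)/(2k-1)>3$. For $m\leq2k-2$
every term in \eqref{yang} vanishes. For $m=2k-1$ the sum equals
\begin{equation}
 (z-3)\big(k(z-1)+(k-1)(z-9)\big)=0.
\end{equation}
Hence this sequence is admissible, and $S_k\geq z$.
\end{proof}

By Theorem~\ref{tdir}, none of the sequences used for the lower bound with $k\geq3$ occurs at the
beginning of a Dirichlet spectrum. The shortest of them is $1,1,1,3,3,21/5$.

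\end{document}
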